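\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\ee{{\varepsilon}}
\def\mm{{\mathfrak m}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\lqs{\leqslant}
\def\gqs{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{adef}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{Markov numbers in short intervals and the gaps between them}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zagier's count of the Markov numbers suggests that a Markov number $m$ lies at distance about $m/\log m$ from the next. We confirm this up to a factor $(\log m)^\ee$. His asymptotic formula is shown to hold in almost all intervals of length $X/(\log X)^{1-\ee}$ near $X$, and as a lower bound in all of them. In the other direction, almost every Markov number $m$ has no other within distance $m/(\log m)^{1+\ee}$. Both exponents are best possible, and the results extend to trees of integer solutions of $x^2+y^2+z^2-xyz=D$ for $D\neq 4$. The main step is a version of Roth's theorem for the slopes of the McShane--Rivin norm ball.
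\end{abstract}

\section{Introduction}

A Markov number is a coordinate of a positive integer solution of $x^2+y^2+z^2=3xyz$. The list starts $1,2,5,13,29,34$. Once tripled, these solutions belong to the case $D=0$ of
\begin{equation}\label{mar}
x^2+y^2+z^2-xyz=D,
\end{equation}
and we follow O'Sullivan \cite{os} in treating all $D$ together. Take an integer solution $(s_0,u_0,t_0)$ with $s_0,t_0>2$ and $u_0>s_0t_0/2$. Give each primitive vector in $\Z_{\gqs0}^2$ a label by the rules
\[
m_{(1,0)}=s_0,\quad m_{(1,1)}=u_0,\quad m_{(0,1)}=t_0,\qquad m_{2v+w}=m_vm_{v+w}-m_w\quad\text{if }\det(v,w)=\pm1 .
\]
We call the result an {\em integer tree} $T$. It is a strictly rising tree in the language of \cite{os}. The tree $(3,15,6)$ carries the tripled Markov numbers.

List the labels, with multiplicity, as $\mu_1\lqs\mu_2\lqs\cdots$, and let $M(X)$ count those that are at most $X$. Then
\begin{equation}\label{zag}
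M(X)=C_T(\log X)^2+O(\log X\log\log X).
\end{equation}
For the Markov numbers this is Zagier's theorem \cite{z82}, with $C_T\approx0.1807$ and the error term of McShane and Rivin \cite{mr}; see \cite{ris} for recent work on this count. The general case is \cite[Thm.~6.3]{os}.

So the average of $\log(\mu_{n+1}/\mu_n)$ near $X$ has order $1/\log X$. However, \eqref{zag} does not by itself place a label in $(X,2X]$, and even an error term of square root size would only reach intervals $(X,Xe^h]$ with $h$ about $(\log X)^{-1/2}$. Our first result comes within an arbitrarily small power of the average spacing.

\begin{theorem}\label{short}
Let $T$ be an integer tree with $D\neq4$, and let $0<\ee<1$. As $X\to\infty$,
\begin{equation}\label{low}
M(Xe^h)-M(X)\gqs(2C_T-o(1))\,h\log X
\end{equation}
uniformly for $(\log X)^{-1+\ee}\lqs h\lqs1$. This is an asymptotic equality for almost all $X$, in the sense that
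\begin{equation}\label{mean}
\frac1L\int_L^{2L}\bigl|M(e^{t+h})-M(e^t)-2C_T\,ht\bigr|\,dt=o(hL)
\end{equation}
as $L\to\infty$, uniformly for $L^{-1+\ee}\lqs h\lqs1$.
\end{theorem}

The second result shows that the labels rarely cluster below this scale. The hypothesis $s_0\neq t_0$ removes the trees with a mirror symmetry.

\begin{theorem}\label{gaps}
Let $T$ be an integer tree with $D\neq4$ and $s_0\neq t_0$, and let $\ee>0$. Then
\[
\frac{\mu_n}{(\log\mu_n)^{1+\ee}}\ \lqs\ \mu_{n+1}-\mu_n\ \lqs\ \frac{\mu_n}{(\log\mu_n)^{1-\ee}},
\]
where the upper bound holds for all large $n$, and the lower bound for all $n$ outside a set of density zero.
\end{theorem}

The exponent $1$ in both theorems is best possible, by \eqref{zag}. Both fail for $D=4$, where the numbers $\cosh^{-1}(\mu_n/2)$ of an integer tree lie in an arithmetic progression; see \cite[Sect.~10]{os}.

\vskip 3mm\noindent
$\bullet$ {\bf Uniqueness.} The conjecture of Frobenius \cite{fro,aig} says that no label of the tree $(3,15,6)$ is repeated. Doan, Li and Nguyen \cite{dln} bound the multiplicity of a label $m$ by $O((\log\log m)^2)$; see also \cite{gms}. We do not prove the conjecture. Theorem \ref{gaps} is a quantitative form of the following weaker statement.

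\begin{cor}
Almost all Markov numbers satisfy the uniqueness conjecture. The number of distinct Markov numbers up to $X$ is asymptotic to $C_T(\log X)^2$.
\end{cor}

\noindent
$\bullet$ {\bf Slopes.} The labels are encoded by a function $\Phi$ on $[0,1]$, studied in \cite{mr,fock,hin,os}, or equivalently by a homogeneous function $N$ with $m_v=2\cosh N(v)$. Let $f_\theta$ be the linear form tangent to $N$ in the irrational direction $\theta\in(0,1)$. On short ranges of directions $N$ is extremely close to linear, so the spacing of the labels depends on the rational approximations to the slope of $f_\theta$. Write $|e|$ for the $\ell^1$ norm and put
\[
\cB(H,\ee):=\bigl\{\theta \,:\, |f_\theta(e)|\lqs H^{-1-\ee}\text{ for some }e\in\Z^2\text{ with }0<|e|\lqs H\bigr\}.
\]

\begin{theorem}\label{roth}
For every integer tree with $D\neq4$ and every $\ee>0$, the Lebesgue measure of $\cB(H,\ee)$ tends to $0$ as $H\to\infty$.
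\end{theorem}

This is an arithmetic statement rather than a metric one. To the accuracy that matters, $f_\theta$ takes only $O((\log H)^2)$ values, so the usual measure estimates say nothing. The coefficients of these forms are combinations of logarithms of algebraic numbers of height $H^{O(1)}$, a range in which Baker's bounds are too weak.

\vskip 3mm\noindent
$\bullet$ {\bf A subspace theorem.} Far from the root, differences of the forms $f_\theta$ are values of logarithms of integer power series. Section \ref{sub} proves a subspace theorem for such values, using Pad\'e approximation as in the theory of $G$-functions \cite{cc}. The difficulty is the zero estimate, since our series satisfy no fixed differential equation. We first prove it for special series that do, with the Wronskian method of Osgood \cite{osg} and Steinmetz \cite{ste}. Reduction modulo a prime $p$, through the simplest case of Dwork's congruence, then carries it from one fixed degree $n_0$ to the degree $pn_0$, for every series with the same initial terms. Section \ref{slopes} combines this with Roth's auxiliary polynomial \cite{roth} and the semistability formalism of Faltings and W\"ustholz \cite{fw}; compare \cite{bs}. Theorems \ref{short} and \ref{gaps} are deduced in Sections \ref{int} and \ref{close}. No rate is claimed for the $o(1)$ terms.

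\section{Preliminaries}

From now on $T$ is a fixed integer tree with $D\neq4$. Implied constants may depend on $T$ and $\ee$.

\subsection{Cones}

The {\em direction} of $v=(a,b)\in\R_{\gqs0}^2$ is $\theta_v=b/|v|$. A {\em cone} $\sigma=[u,u']$ is spanned by two vectors of $\Z_{\gqs0}^2$ with determinant $\pm1$, called its {\em edges}. Its {\em labels} are $m_u,m_{u'}$ and its {\em mediant} is $u+u'$. We identify it with its interval of directions, of length $1/(|u||u'|)$. The Farey fractions of order $R$ divide $[0,1]$ into the $O(R^2)$ {\em cones of order $R$}, and these satisfy $|u|,|u'|\lqs R<|u+u'|$.

By induction $m_um_{u'}/2<m_{u+u'}\ll m_um_{u'}$ for each cone, and so
\begin{equation}\label{grow}
m_{au+bu'}\gqs2(m_u/2)^a(m_{u'}/2)^b\qquad\text{for coprime }a,b\gqs0.
\end{equation}
In particular $m_v/2\gqs(3/2)^{|v|}$, and $N(v):=\cosh^{-1}(m_v/2)=\log m_v+O(m_v^{-2})$ satisfies $N(v)\asymp|v|$.

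\begin{lemma}\label{edge}
If $s_0\neq t_0$ and the cones $[u,w]$, $[\tilde u,\tilde w]$ have $m_u=m_{\tilde u}$ and $m_w=m_{\tilde w}$, then $u=\tilde u$ and $w=\tilde w$.
\end{lemma}
\begin{proof}
Only the initial cone has labels $s_0,t_0$, so the claim holds for it. Any other cone has labels $a<b$ and arises from a parent cone with labels $a,b'$, where $b'$ is the smaller root of $X^2-abX+a^2+b^2=D$. The claim follows by induction on the distance to the root.
\end{proof}

\subsection{The encoding function}

We need these facts from \cite[Thms.~1.1, 6.3, 9.14 and Props.~4.6, 4.7]{os}. There is a positive function $\Phi$ on $[0,1]$, either convex or concave, with
\[
N(v)=|v|\,\Phi(\theta_v),\qquad C_T=\frac3{\pi^2}\int_0^1\frac{d\theta}{\Phi(\theta)^2}.
\]
It has finite one-sided derivatives, so is Lipschitz, and it is differentiable at irrationals. At $\theta_w\in(0,1)$, with $w$ primitive, $\Phi'$ jumps by $|w|\delta_w$, where
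\[
\delta_w:=\log\frac{m_w^2-D}{m_w^2-4}\sim\frac{4-D}{m_w^2}.
\]
The $\delta_w$ all have the same sign. By the generalized identity of Hines, the jumps account for the whole variation of $\Phi'$.

The tangent form is $f_\theta(a,b)=(a+b)\Phi(\theta)+(b-(a+b)\theta)\Phi'(\theta)$, and $\|f_\theta\|\asymp1$. Its Stieltjes differential in $\theta$ is $(b-(a+b)\theta)\,d\Phi'(\theta)$. Therefore
\begin{align}
f_{\theta'}-f_\theta&=\sum_{\theta<\theta_w<\theta'}\delta_w\det(w,\cdot\,)\qquad(\theta<\theta'),\label{jump}\\
N(v)-f_\theta(v)&=\sum_{\theta_w\text{ between }\theta,\,\theta_v}\delta_w\,|\det(w,v)|,\label{defect}
\end{align}
the sums being over primitive $w$. For a cone $\sigma$, let $f_\sigma$ be the linear form that agrees with $N$ on its edges.

\begin{lemma}\label{flat}
There is $c>0$ so that the following hold for each cone $\sigma=[u,u']$ with mediant $w_0$.
\begin{enumerate}
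\item Summing over the other primitive $w$ interior to $\sigma$, we have $\sum|\delta_w||w|^2\ll|\delta_{w_0}||w_0|^2e^{-c\min(|u|,|u'|)}$.
\item For irrational $\theta$ and primitive $v$ in $\sigma$, we have $\|f_\theta-f_\sigma\|\ll e^{-c|w_0|}$ and $|N(v)-f_\sigma(v)|\ll|v|e^{-c|w_0|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $w=au+bu'$, \eqref{grow} gives $|\delta_w/\delta_{w_0}|\ll(m_u/2)^{2-2a}(m_{u'}/2)^{2-2b}$, and (i) follows. Then \eqref{defect} gives $|N(v)-f_\theta(v)|\ll|v||w_0|^2|\delta_{w_0}|$. Taking $v=u,u'$ bounds $f_\theta-f_\sigma$, and (ii) follows.
\end{proof}

\section{The formal tree}

Now let $x,y$ be variables. Write $\mm$ for the maximal ideal of $\Q[[1/x,1/y]]$ and put $\cS=\Q[[1/x,1/y]][x,y]$. The {\em degree} of an element of $\cS$ is the largest $a+b$ over its monomials $x^ay^b$, with $\deg0=-\infty$. Let $U$ be the group of convergent power series in $1/x,1/y$ with integer coefficients and constant term $1$.

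Equation \eqref{mar} has a root $z\in xyU$. Put $g=2z-xy$. The polynomial $g^2=x^2y^2-4(x^2+y^2-D)$ is not a square, so the ring $\cR=\Z[x,y,z]\subset\cS$ is free over $\Z[x,y]$ with basis $1,z$. Let $\cR_d$ be the group of elements $a+bz$ where $a$ has degree at most $d$, and $b$ at most $d-1$, in each of $x,y$. Then
\begin{equation}\label{rank}
\operatorname{rank}\cR_d\gqs2d^2,\qquad\cR_d\subset x^dy^d\,\Z[[1/x,1/y]].
\end{equation}

The base triple $(x,z,y)$ generates a {\em formal tree}. Its label at $v=(a,b)$ is $\mathbf m_v=\lambda_v+\lambda_v^{-1}$, with $\mathbf m_v,\lambda_v\in x^ay^bU$. For a cone $\sigma$, let $\mathbf f_\sigma$ be the linear form with value $\log\lambda_v\in\cS[\log x,\log y]$ at each edge $v$. If a cone $[u,u']$ of $T$ has large labels $x_0,y_0$, then evaluating at $(x_0,y_0)$ sends $z$ to $m_{u+u'}$. So it sends $\cR$ into $\Z$, and sends $\mathbf f_\sigma$ to the form $f_\sigma$ of $T$, with $\sigma$ and $f_\sigma$ written in the basis $u,u'$.

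\begin{lemma}\label{pos}
Every nonzero $a\in\cR$ has $\deg a\gqs0$.
\end{lemma}
\begin{proof}
Suppose $\deg a<0$. Fix a cone $[v,w]$ of $T$ and evaluate $a$ at the labels of $[w+(j+1)v,w+jv]$. These tend to infinity with ratio tending to $e^{N(v)}$. The values of $a$ are integers tending to $0$, so they vanish for large $j$. Hence the leading form of the norm of $a$ to $\Z[x,y]$ vanishes at $(e^{N(v)},1)$. As $v$ is arbitrary, the norm is zero and $a=0$.
\end{proof}

Put $w_j=(j,1)$ and $\sigma_j(J)=[w_j,w_{j+1}+Jw_j]$. The next lemma supplies the special series mentioned in the introduction. The {\em coordinates} of a linear form are its values at $(1,0)$ and $(0,1)$.

\begin{lemma}\label{model}
There are linear forms $\mathbf f_*$ and $\Gamma_2,\Gamma_4,\Gamma_6,\dots$ with these properties.
\begin{enumerate}
\item The coordinates of each $\Gamma_j$, and of $G_\sigma:=\mathbf f_\sigma-\mathbf f_*$ for each cone $\sigma$, lie in $\log U$. If $\sigma\subseteq\sigma_j(J)$ then $G_\sigma\equiv\Gamma_j\bmod\mm^J$.
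\item The coordinates of $\Gamma_2,\Gamma_4,\dots$ are linearly independent over $\Q$.
\item Any finite set of these coordinates lies in $\log U_0$, for a finitely generated group $U_0\subset x^\Z y^\Z U$ that is contained in a finite Galois extension $E$ of $\Q(x,y,z)$ and is stable under the Galois group.
\end{enumerate}
\end{lemma}
\begin{proof}
For a cone $[v,v']$ with mediant $w=(a,b)$, put $\lambda^*=\lambda_v\lambda_{v'}$ and $\Delta_w=\log(\lambda_w/\lambda^*)$. The triple $(\mathbf m_v,\mathbf m_{v'},\lambda^*+1/\lambda^*)$ satisfies \eqref{mar} with $4$ in place of $D$. Subtracting the two equations, as in \cite{z82},
\[
(\lambda_w-\lambda^*)\Bigl(1-\frac1{\lambda_w\lambda^*}\Bigr)\Bigl(\mathbf m_w+\lambda^*+\frac1{\lambda^*}-\mathbf m_v\mathbf m_{v'}\Bigr)=D-4 .
\]
The third factor lies in $x^ay^bU$, so $\deg\Delta_w=-2|w|$. Passing from $[v,v']$ to $[v,w]$ changes the coordinates of $\mathbf f_\sigma$ by integer multiples of $\Delta_w$.

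For any cone $[v,w]$, the recurrence gives $\mathbf m_{w+kv}=\alpha\lambda_v^k+\alpha'\lambda_v^{-k}$, where
\[
\alpha=\frac{\mathbf m_{w+v}-\lambda_v^{-1}\mathbf m_w}{\lambda_v-\lambda_v^{-1}},\qquad\alpha\alpha'=\frac{\mathbf m_v^2-D}{\mathbf m_v^2-4}.
\]
Both $\alpha$ and $\alpha'$ lie in $x^\Z y^\Z U$, and inverting $\lambda_v$ exchanges them. As $k\to\infty$, the form $\mathbf f_{[v,w+kv]}$ tends $\mm$-adically to the form $\mathbf f_{v;w}$ with values $\log\lambda_v$ at $v$ and
\[
\log\alpha=\log\lambda_w+\sum_{k\gqs1}\Delta_{w+kv}
\]
at $w$. Define $\mathbf f_*=\mathbf f_{(1,0);(0,1)}$ and $\Gamma_j=\mathbf f_{w_j;w_{j+1}}-\mathbf f_*$. Then (i) holds. For (iii), let $U_0$ be generated by $x,y$ and the relevant $\lambda_v,\alpha,\alpha'$. Finally
\[
\Gamma_j(w_j)=-\sum_{i>j}\Delta_{w_i},\qquad\Gamma_j(w_{j+1})=-\sum_{i>j+1}\Delta_{w_i}+\sum_{k\gqs1}\Delta_{w_{j+1}+kw_j}
\]
have degrees $-2j-4$ and $-2j-6$. These are all different for $j=2,4,\dots$, which gives (ii).
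\end{proof}

Logarithms of algebraic functions that are multiplicatively independent modulo constants are algebraically independent over $\C(x,y)$; this classical fact is a case of \cite[Thm.~3]{ax}. It applies to a basis of $U_0$. By (ii), the coordinates of the $\Gamma_j$ are therefore algebraically independent.

\section{A subspace theorem on the tree}\label{sub}

Fix a finite list $\Gamma$ of distinct coordinates of $\Gamma_2,\Gamma_4,\dots$, and a list $Y$ of indeterminates of the same length.

\begin{adef}
A {\em system} consists of linear forms $\Lambda_1(Y;P),\dots,\Lambda_r(Y;P)$ in $P=(P_1,\dots,P_r)$, each with integer coefficients and homogeneous in $Y$, and real {\em weights} $c_1,\dots,c_r$ with sum $0$. It is {\em semistable} if for every subspace $W\subseteq\Q^r$ there is a set $I$ of $\dim W$ indices such that the forms $\Lambda_k|_W$, $k\in I$, are independent over $\Q(Y)$ and $\sum_{k\in I}c_k\lqs0$.
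\end{adef}

Fix a semistable system for the rest of this section.

\subsection{The zero estimate for $\Gamma$}

\begin{prop}\label{wron}
Let $\eta>0$. For all large $n$, the only $P\in\cR^r$ with $\deg\Lambda_k(\Gamma;P)\lqs(c_k-\eta)n$ for every $k$ is $P=0$.
\end{prop}
\begin{proof}
Suppose $P\neq0$ is such a vector. The matrix of the forms $\Lambda_k(\Gamma;\cdot)$ is nonsingular, so each $P_i$ has degree at most $Cn$ for a constant $C>0$. Choose a $\Q$-basis $a_1,\dots,a_q$ of the span of the $P_i$ from among them, and write $P=\sum a_ih_i$. The vectors $h_i\in\Q^r$ are a basis of a subspace $W$. Let $I$ be the set that semistability provides for $W$.

Take $U_0$ and $E$ from Lemma \ref{model}, and let $\phi$ be the list of logarithms of a basis of $U_0$. The members of $\Gamma$ are independent linear forms in $\phi$. Let $b$ bound the degrees of the $\Lambda_k$ in $Y$, and let $\nu(S)$ be the number of monomials in $\phi$ of degree at most $S$. Fix $S$ so large that
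\[
C\bigl(\nu(S+b)-\nu(S)\bigr)\lqs\eta\,\nu(S)/2.
\]
Let $V$ be the $\Q$-span of the functions $a_i\phi^\alpha$ with $|\alpha|\lqs S+b$. These are linearly independent over $\C$. So they have a nonzero generalized Wronskian $\mathcal W$ for the derivations $x\partial_x,y\partial_y$, using derivatives of order less than $\dim V$; see \cite{bd}.

We first bound $\deg\mathcal W$ from below. The translations $\phi\mapsto\phi+t$, with $t$ rational, are automorphisms of $E[\phi]$ that commute with the derivations and act unipotently on $V$. They fix $\mathcal W$, so $\mathcal W\in E$. The Galois group acts on $E[\phi]$ through its actions on $E$ and $U_0$. It too commutes with the derivations, and acts on $V$ with determinant $\pm1$. Hence $\mathcal W^2\in\Q(x,y,z)$. Setting $\phi=0$ and taking the trace from $E$ expresses $\mathcal W^2$ as a polynomial in the derivatives of the $a_i$. This polynomial has coefficients in $\Q(x,y,z)$ and comes from a finite list that is independent of $P$ and $n$. A derivative of order $k$ of an element of $\cR$ lies in $g^{-2k}\cR$. So $a\mathcal W^2\in\cR$ for a fixed nonzero $a\in\cR$, and Lemma \ref{pos} gives $\deg\mathcal W\gqs-O(1)$.

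For the upper bound, give $\log x$ and $\log y$ degree $0$. The derivations do not raise degrees. The $q\nu(S)$ elements $\Lambda_k(\Gamma;P)\phi^\alpha$ of $V$, with $k\in I$ and $|\alpha|\lqs S$, are independent because the matrix $(\Lambda_k(\Gamma;h_i))_{k\in I,\,i\lqs q}$ is nonsingular. Complete them to a basis with some of the $a_i\phi^\alpha$. This changes $\mathcal W$ by a constant factor, so
\[
\deg\mathcal W\lqs\nu(S)\sum_{k\in I}(c_k-\eta)n+q\bigl(\nu(S+b)-\nu(S)\bigr)Cn\lqs-\eta n/2 .
\]
The two bounds are incompatible for large $n$.
\end{proof}

\subsection{Reduction modulo $p$}

Call a list $G$ of series {\em $\kappa$-close} to $\Gamma$ if its members lie in $\log U$ and $G\equiv\Gamma\bmod\mm^\kappa$. The point of the next result is that $\kappa$ does not depend on $p$.

\begin{prop}\label{frob}
Let $\eta>0$ and let $A$ be a positive integer. There are integers $n_0,\kappa,p_0$ with this property. If $G$ is $\kappa$-close to $\Gamma$, $p\gqs p_0$ is prime and $n=pn_0$, then the only $P\in\cR_{An}^r$ with $\deg\Lambda_k(G;P)\lqs(c_k-2\eta)n$ for every $k$ is $P=0$.
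\end{prop}
\begin{proof}
Fix $n_0\gqs2/\eta$ for which Proposition \ref{wron} holds, and $\kappa\gqs(2A+\max|c_k|+2\eta)n_0$. Let $\Gamma^*$ be the truncation of $\Gamma$ modulo $\mm^\kappa$. Send $P\in\cR_{An_0}^r$ to the terms of $\Lambda_k(\Gamma^*;P)$ of degree greater than $(c_k-\eta)n_0$, for all $k$. The truncation does not affect these terms, so this linear map is injective. It has a fixed rational matrix, and so remains injective modulo all primes $p\gqs p_0$. We take $p_0>\kappa+2$.

Let $F=1+F_1\in U$. Modulo $\mm^{p\kappa}$, the series $\log F$ involves only the terms $\pm F_1^i/i$ with $i<p\kappa<p^2$. So $p\log F$ is $p$-integral to this order, and only the terms with $p\mid i$ survive modulo $p$:
\[
p\log F\equiv\sum_{1\lqs i<\kappa}\frac{(-1)^{i-1}}iF_1^{\,pi}\equiv\Bigl(\sum_{1\lqs i<\kappa}\frac{(-1)^{i-1}}iF_1^{\,i}\Bigr)^p\pmod{p,\ \mm^{p\kappa}}.
\]
Hence $pG\equiv(\Gamma^*)^p$ modulo $(p,\mm^{p\kappa})$, where powers of lists and vectors are taken coordinatewise.

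Suppose $P\neq0$ satisfies the stated bounds. We may assume that its reduction $\bar P$ modulo $p$ is nonzero. By the choice of $\kappa$, the bounds persist when $G$ is truncated modulo $\mm^{p\kappa}$. By homogeneity they persist when $G$ is multiplied by $p$. Therefore, in characteristic $p$,
\begin{equation}\label{modp}
\deg\Lambda_k\bigl((\Gamma^*)^p;\bar P\bigr)\lqs(c_k-2\eta)pn_0 .
\end{equation}
Write $\bar P=P'+gP''$ with $P',P''\in\mathbb F_p[x,y]^r$. Then $g^{p-1}\bar P=g^{p-1}P'+g^pP''$, and $g^{p-1}$ is a polynomial of degree $p-1$ in each of $x,y$. Sorting monomials by their exponents modulo $p$ gives
\[
g^{p-1}\bar P=\sum_{0\lqs i,j<p}x^iy^jP_{ij}^{\,p}\qquad\text{with}\qquad P_{ij}\in(\cR_{An_0}/p)^r .
\]
Consequently
\[
g^{p-1}\Lambda_k\bigl((\Gamma^*)^p;\bar P\bigr)=\sum_{0\lqs i,j<p}x^iy^j\Lambda_k(\Gamma^*;P_{ij})^p .
\]
Different summands have no monomial in common, and $\deg g=2$. So \eqref{modp} implies
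\[
\deg\Lambda_k(\Gamma^*;P_{ij})\lqs(c_k-2\eta)n_0+2\lqs(c_k-\eta)n_0 .
\]
By injectivity every $P_{ij}$ is zero. Then $\bar P=0$, a contradiction.
\end{proof}

\subsection{Values at the labels of $T$}

Call a pair $x_0,y_0>1$ {\em $Q$-generic} if $|a\log x_0-b\log y_0|\gqs Q$ for all integers $a,b$, not both zero, with $|a|,|b|\lqs Q$. This forces $x_0,y_0\gqs e^Q$. If $F\neq0$ is a fixed convergent power series in $1/x,1/y$ and $Q$ is large, then
\begin{equation}\label{gen}
|F(x_0,y_0)|\gg_F y_0^{\,2\deg F}\qquad\text{for $Q$-generic pairs with }y_0\lqs x_0\lqs y_0^2 .
\end{equation}
Indeed, the terms of degree below $2\deg F$ contribute $O(y_0^{2\deg F-1})$. Of the finitely many others, the largest monomial is at least $y_0^{2\deg F}$ and exceeds the rest by a factor $e^Q$.

\begin{theorem}\label{subs}
There are $\kappa$, $\nu_1$ and $\beta\in(0,1]$ such that, for every $G$ that is $\kappa$-close to $\Gamma$ and every $\nu_2$, the following holds when $Q$ is large enough. Let $x_0,y_0$ be the labels of a cone of $T$, and suppose
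\begin{equation}\label{adm}
x_0,y_0\text{ is $Q$-generic},\qquad y_0\lqs x_0\lqs y_0^{1+\beta},\qquad y_0^{\nu_1}\lqs H\lqs y_0^{\nu_2}.
\end{equation}
Then there are $r$ linearly independent $P\in\Z^r$ with $|\Lambda_k(G(x_0,y_0);P)|\lqs H^{c_k+4}$ for every $k$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{frob} with $\eta=1/(4r)$ and $A$ large in terms of the weights. Let $n=pn_0$ and $d=An$. Let $V$ be the space of $P\in(\Q\cR_d)^r$ with $\deg\Lambda_k(G;P)\lqs(c_k+1)n$ for all $k$. For bounded $t$, the number of monomials $x^ay^b$ with $a,b\lqs d$ and $a+b>tn$ is $2d^2-2tdn+O(n^2+d)$. By \eqref{rank} and $\sum c_k=0$,
\[
\dim V\gqs2rdn-O(n^2+d).
\]

We claim that $V$ spans $\Q(x,y,z)^r$. If not, there is a nontrivial relation $\sum b_k\Lambda_k(G;P)=0$ on $V$, with $b_k\in\cS$. Choose $k_0$ to maximize $\deg b_k+c_kn$. If $\deg\Lambda_k(G;P)\lqs(c_k-2\eta)n$ for all $k\neq k_0$, then the relation gives the same for $k_0$, and $P=0$ by Proposition \ref{frob}. So $P\in V$ is determined by the terms of $\Lambda_k(G;P)$, $k\neq k_0$, with degrees in $((c_k-2\eta)n,(c_k+1)n]$. Thus
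\[
\dim V\lqs2(r-1)(1+2\eta)dn+O(n^2+d)\lqs(2r-1)dn+O(n^2+d).
\]
The implied constants depend only on the weights, so this is impossible once $A$ and $p$ are large.

Choose $r$ vectors in $V\cap\cR_d^r$ with nonzero determinant. For each of them, $\Lambda_k(G;P)$ is $x^dy^d$ times a convergent power series of degree at most $(c_k+1)n-2d$. With $\beta=1/A$, its value at $(x_0,y_0)$ is
\[
\ll(x_0/y_0)^dy_0^{(c_k+1)n}\lqs y_0^{(c_k+2)n}.
\]
If $\nu_1$ is large, the prime number theorem gives a large $p$ with $H\lqs y_0^n\lqs H^{1+1/(2+\max|c_k|)}$. The value is then $O(H^{c_k+3})$. Since $n\lqs2\nu_2$, only finitely many vectors are ever used. So for large $Q$ the implied constant is less than $H$, and by \eqref{gen} the determinant does not vanish at $(x_0,y_0)$.
\end{proof}

\section{Rational approximations to the slopes}\label{slopes}

Fix $0<\ee\lqs1$. Inside a deep cone each $f_\sigma$ is the value of $\mathbf f_*+G_\sigma$. Theorem \ref{subs} controls the $G_\sigma$, but not the common part $\mathbf f_*$, which involves $\log x$ and $\log y$. We treat its two coordinates as unknowns. This costs little when many directions are used at once.

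\subsection{The auxiliary forms}

Let $\mathcal M$ be the $2^K$-dimensional space of multilinear forms on $(\Q^2)^K$. For a linear form $f$ with coordinates $f_1,f_2$, put $f^\perp=(f_2,-f_1)$. Let $\xi$ and $Y_1,\dots,Y_K$ be linear forms with indeterminate coordinates. For $P\in\mathcal M$ and $I\subseteq\{1,\dots,K\}$, let $P_I(\xi,Y)$ be the value of $P$ when its $i$th argument is $(1,0)$ for $i\in I$ and $(\xi+Y_i)^\perp$ otherwise.

\begin{lemma}\label{aux}
For large $K$ there are a nonzero subspace $\cH\subseteq\mathcal M$, a number $\omega$ with $(2+\ee)\omega\gqs K+6$, and a semistable system on $\cH$ with weights of the form $c_k=(2+\ee)(i_k-\omega)$, with the following property. For some nonzero $B\in\Z[Y]$ and every $I$, the form $P\mapsto B(Y)P_I(\xi,Y)$ on $\cH$ is a combination of the $\Lambda_k$ with $i_k\lqs|I|$, with coefficients in $\Z[\xi,Y]$.
\end{lemma}

Here $\cH$ is identified with $\Q^r$ by a basis of forms with integer coefficients.

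\begin{proof}
Expand $P_I$ in the two coordinates of $\xi$. This gives at most $(K+1)^2$ coefficients, each linear in $P$ and homogeneous in $Y$. Call them {\em conditions} of {\em level} $|I|$. Setting $\xi=0$ shows that the conditions span the dual of $\mathcal M$ over $\Q(Y)$. For a nonzero subspace $W$, let $\omega(W)$ be the least average level of a set of conditions that restricts to a basis of the dual of $W$ over $\Q(Y)$.

For fixed $t<1/2$, there are at most $(K+1)^2\sum_{i\lqs tK}\binom Ki=o(2^K)$ conditions of level at most $tK$. So $\omega(\mathcal M)\gqs(1/2-o(1))K$. Choose $\cH$ with $\omega:=\omega(\cH)$ maximal. Then $(2+\ee)\omega\gqs K+6$ for large $K$.

Let $\Lambda_1,\dots,\Lambda_r$ be conditions realizing $\omega(\cH)$, with levels $i_k$. The weights have sum $0$. On $\cH$, a condition of level $i$ is a $\Q(Y)$-combination of the $\Lambda_k$ with $i_k\lqs i$, since otherwise an exchange would lower the average. Clearing denominators gives $B$. Finally, let $0\neq W\subseteq\cH$. In a set realizing $\omega(W)$, we can exchange the members one at a time for forms $\Lambda_k$ of no greater level. As $\omega(W)\lqs\omega$, the system is semistable.
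\end{proof}

\subsection{Cones that avoid $\cB(H,\ee)$}

\begin{prop}\label{hole}
There are $K,J,\nu_1,\beta$ such that, for every $\nu_2$, the following holds when $Q$ is large enough. Suppose the labels of a cone $[u,u']$ satisfy \eqref{adm}. Then at least one of the cones $\sigma_j(J)$, $j=2,4,\dots,4K$, taken in the basis $u,u'$, is disjoint from $\cB(H,\ee)$.
\end{prop}
\begin{proof}
Take $K$ and the system from Lemma \ref{aux}. A {\em selection} picks an index $j(i)\in\{4i-2,4i\}$ for each $i\lqs K$. It gives the list $\Gamma$ of coordinates of $\Gamma_{j(1)},\dots,\Gamma_{j(K)}$, and $B(\Gamma)\neq0$ by algebraic independence. Choose $\kappa,\nu_1,\beta$ to serve in Theorem \ref{subs} for all selections. Choose $J\gqs\kappa$ with $B(\Gamma)\notin\mm^J$ for all selections, and increase $\nu_1$ to exceed $2J+16K$.

Suppose each $\sigma_j(J)$ contains some $\theta_j\in\cB(H,\ee)$, with a corresponding primitive vector $e_j$. Implied constants may now depend on $\nu_2$. Work in the basis $u,u'$, and let $\tau_j$ be the cone of order $R$ containing $\theta_j$. Since $|u|,|u'|\asymp\log H$, Lemma \ref{flat} lets us fix $R$, depending on $\nu_2$, so that $\tau_j\subseteq\sigma_j(J)$ and $f_j:=f_{\tau_j}$ satisfies $|f_j(e_j)|\lqs2H^{-1-\ee}$. There are only finitely many possibilities for the series $G_{\tau_j}$. We have
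\[
f_j=\xi+G_{\tau_j}(x_0,y_0),\qquad\xi:=\mathbf f_*(x_0,y_0)=(\log x_0,\log y_0)+O(1),
\]
and the coordinates of $e_j$ are $O(H\log H)$. Hence
\begin{equation}\label{dec}
e_j=a_jf_j^\perp+b_j\cdot(1,0)\qquad\text{with}\qquad a_j\ll H\log H,\quad b_j\ll H^{-1-\ee}.
\end{equation}

Fix a selection. The list $G$ of coordinates of the $G_{\tau_{j(i)}}$ is $J$-close to $\Gamma$ by Lemma \ref{model}. So $\deg B(G)>-J$, and $|B(G(x_0,y_0))|\gg1/H$ by \eqref{gen}. Each of the $r$ integer forms $P\in\cH$ from Theorem \ref{subs} then satisfies
\[
|P_I(\xi,G(x_0,y_0))|\ll H^{(2+\ee)(|I|-\omega)+5}(\log H)^{O(1)}
\]
for all $I$. Expanding with \eqref{dec},
\[
|P(e_{j(1)},\dots,e_{j(K)})|\ll H^{K-(2+\ee)\omega+5}(\log H)^{O(1)}\ll H^{-1/2}.
\]
The left side is an integer, so it is zero. Thus every form in $\cH$ vanishes on every selection. As $\cH\neq0$, some pair $e_j,e_{j+2}$ with $j=4i-2$ is linearly dependent.

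Both $f_{\theta_j}$ and $f_{\theta_{j+2}}$ are then at most $1/H$ in absolute value at $e_j$, so their determinant is $O(1/H)$. By \eqref{jump} this determinant is $\pm\sum\delta_wf_{\theta_j}(w)$, summed over the $w$ between the two directions. Here $f_{\theta_j}(w)\gqs1$, and one of the $w$ is $w_{j+1}$. So the determinant is $\gg y_0^{-16K}$ in absolute value, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{roth}]
Let $\cB_R$ be the union of the cones of order $R$ that meet $\cB(H,\ee)$. Take one of them, $[v,v']$, with $|v|\lqs|v'|$. The cones $[v'+iv,v'+(i+1)v]$ with $0\lqs i<|v'|/|v|$ fill at least half of it, and their edges have sizes between $R/2$ and $3R$. Inside each such cone $[w,w']$ take
\[
[u,u']=[w'+(k+1)w,\ w'+kw].
\]
For a large constant $k$, its labels satisfy $y_0\lqs x_0\lqs y_0^{1+\beta}$ and $\log y_0\asymp R$. Its subcones $\sigma_j(J)$ have edges of size at most $\Omega R$, for a constant $\Omega>1$ that is independent of $\nu_2$. Each is therefore a union of cones of order $\Omega R$, and takes up a proportion at least $1/(4\Omega^2)$ of $[w,w']$.

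Few of the cones $[u,u']$ fail to be $Q$-generic. As $\Phi$ is Lipschitz, failure implies $a|u|-b|u'|=O_Q(1)$ for a nonzero integer pair $(a,b)$ bounded by $Q$. There are $O_Q(R)$ such pairs $|u|,|u'|$, and each belongs to at most two cones. Proposition \ref{hole} now gives
\[
|\cB_{\Omega R}|\lqs\Bigl(1-\frac1{8\Omega^2}\Bigr)|\cB_R|+O_Q(1/R)\qquad\text{for}\qquad\frac{C_1\log H}{\nu_2}\lqs R\lqs C_2\log H,
\]
with $C_1,C_2>0$ independent of $\nu_2$. Given $n$, choose $\nu_2$ large enough that this can be applied $n$ times in succession. Then $\limsup_{H\to\infty}|\cB(H,\ee)|\lqs(1-1/(8\Omega^2))^n$, and $n$ is arbitrary.
\end{proof}

\section{Tree numbers in short intervals}\label{int}

In the last two sections $L$ is large and $\ell=\log L$. A {\em fine cone} is a cone of order $C_3\ell$, with $C_3$ chosen by Lemma \ref{flat} so that
\begin{equation}\label{fine}
\|f_\theta-f_\sigma\|\lqs L^{-10},\qquad|N(v)-f_\sigma(v)|\lqs|v|L^{-10}
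\end{equation}
throughout each fine cone $\sigma$. There are $O(\ell^2)$ of them.

\begin{proof}[Proof of Theorem \ref{short}]
Put $L=\log X$. After renaming $\ee$, we may assume $h\gqs L^{-1+3\ee}$. Let $H=L^{1-2\ee}$, and let $\sigma=[u,u']$ be a fine cone containing an irrational $\theta\notin\cB(H,\ee)$. By Theorem \ref{roth} these cones have total length $1-o(1)$.

The convex set $|e|\lqs H$, $|f_\theta(e)|\lqs H^{-1-\ee}$ has area $\asymp H^{-\ee}$ and contains no nonzero lattice point. By Minkowski's second theorem, $\Z^2$ has a basis $e_1,e_2$ with
\[
|e_i|\ll H^{1+\ee}\lqs L^{1-\ee},\qquad|f_\sigma(e_i)|\ll1/H\lqs hL^{-\ee}.
\]
Consider the parallelogram $\Pi$ of points $v=au+bu'$ with
\[
0<b<L/N(u'),\qquad L+L^{-2}<f_\sigma(v)<L+h-L^{-2}.
\]
It is interior to $\sigma$ and has area $(1+o(1))hL/(N(u)N(u'))$. By \eqref{fine}, its primitive points have labels in $(X,Xe^h]$. When $\Pi$ is mapped affinely to the unit square, $e_1$ and $e_2$ get length $O(\ell^2L^{-\ee})$. So all but $o(1)$ of $\Pi$ can be tiled by boxes of side $S=\lfloor L^{\ee/2}\rfloor$ in the basis $e_1,e_2$.

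Each box contains $(6/\pi^2+o(1))S^2$ primitive points. To see this, sieve its coordinates $(i,j)$ by the primes up to a large constant $p_1$. The primes between $p_1$ and $S$ remove $O(S^2/p_1)$ further points. Since $i\ll L^2$, each $i\neq0$ has $O(1)$ prime factors above $S$, so these primes and the column $i=0$ remove $O(S)$ points.

Summing over $\sigma$ gives a Riemann sum:
\[
M(Xe^h)-M(X)\gqs\Bigl(\frac6{\pi^2}-o(1)\Bigr)hL\sum_\sigma\frac1{|u||u'|\,\Phi(\theta_u)\Phi(\theta_{u'})}=(2C_T-o(1))hL .
\]
This is \eqref{low}. It shows that the negative part of $M(e^{t+h})-M(e^t)-2C_Tht$ is $o(hL)$ on $[L,2L]$. By \eqref{zag} the mean of this function is also $o(hL)$, and \eqref{mean} follows.
\end{proof}

\section{Close pairs of tree numbers}\label{close}

\begin{theorem}\label{rep}
Suppose $s_0\neq t_0$ and $0<\ee\lqs1$. Only $o(L^2)$ primitive $v$ with $N(v)\lqs L$ have a {\em partner}, meaning a primitive $v'\neq v$ with $|N(v)-N(v')|\lqs L^{-1-\ee}$.
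\end{theorem}

We show that many partners would produce an approximate linear symmetry of $N$, and then that there is none. Say that $\gamma\in\mathrm{GL}_2(\Q)$ has {\em height} at most $Z$ if each of $\gamma,\gamma^{-1}$ has norm and a common denominator at most $Z$. Write $\gamma\theta$ for the direction of the image of the ray $\theta$, when this image lies in the positive quadrant.

\subsection{An approximate symmetry}

\begin{lemma}\label{sym}
Suppose that $\gg L^2$ vectors have partners, and put $Z=(\log\ell)^4$. Then there are $\gamma\neq1$ of height $O(Z)$ and a set $\cE$ of irrational directions, of measure $\gg1/Z$, with
\begin{equation}\label{match}
\|f_\theta-f_{\gamma\theta}\circ\gamma\|\lqs1/L\qquad(\theta\in\cE).
\end{equation}
\end{lemma}
\begin{proof}
We use two standard facts. A symmetric convex body with successive minima $\lambda_i$ contains $\asymp\prod\max(1,1/\lambda_i)$ lattice points. In particular, if these points span the space, their number is $\ll$ the volume divided by the covolume. Also, $O(\ell^4)$ intervals of total length $t$ contain the directions of $O(tL^2+\ell^4L)$ vectors with $N(v)\lqs L$.

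Fix one partner $v'$ for each $v$ that has one. Discard the $v$ whose fine cone has all its irrational directions in $\cB(L^{1+\ee/3},\ee/4)$. Group the rest by the fine cones $\sigma\ni v$ and $\sigma'\ni v'$, and discard the groups with fewer than $L^2/\ell^5$ members. By Theorem \ref{roth} this loses $o(L^2)$ vectors.

The pairs $(v,v')$ of a remaining group lie in the convex body $\mathcal K\subset\R^4$ given by
\[
|v|,|v'|\lqs C_4L,\qquad|f_\sigma(v)-f_{\sigma'}(v')|\lqs2L^{-1-\ee}.
\]
Put $t=L^{\ee/4}$. Two lattice points of $t\mathcal K$ with the same $v'$ differ by a vector $e$ with $|e|\ll L^{1+\ee/4}$ and $|f_\sigma(e)|\ll L^{-1-3\ee/4}$. Since $\sigma$ was not discarded, $e=0$. So $t\mathcal K$ has $O(t^2L^2)$ lattice points. If the lattice points of $\mathcal K$ spanned three or more dimensions, then $t\mathcal K$ would have $\gg t^3L^2/\ell^5$ of them, which is too many. Hence they span a plane. The $v$ in the group are distinct, as are the $v'$, so this plane is the graph of some $\gamma\in\mathrm{GL}_2(\Q)$. Thus $v'=\gamma v$ throughout the group, and $\gamma\neq1$.

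Suppose $v'=\gamma v$ for $\gg L^2/Z'$ vectors $v$, where $Z'\lqs\ell^5$. They lie in the lattice $\Z^2\cap\gamma^{-1}\Z^2$ and in a convex set of area $\ll L^2/\max(1,\|\gamma\|)$. So $\|\gamma\|$ and the index of this lattice are $O(Z')$. The same applies to $\gamma^{-1}$, so $\gamma$ has height $O(Z')$. For each group this gives height $O(\ell^5)$. Comparing areas in the same way gives $\|f_\sigma-f_{\sigma'}\circ\gamma\|\ll\ell^5L^{-2}$, so \eqref{match} holds on $\sigma\cap\gamma^{-1}\sigma'$.

It remains to reduce the number of matrices. Let $\tau\supseteq\sigma$ and $\tau'\supseteq\sigma'$ be cones of order $C_5\log\ell$, with $C_5$ so large that $\|f_\theta-f_\tau\|\lqs\ell^{-100}$ on all cones of this order. Then $\|f_\tau\circ\gamma^{-1}-f_{\tau'}\|\ll\ell^{-95}$. Suppose two different matrices $\gamma_1,\gamma_2$ occur with the same $\tau,\tau'$. Clearing denominators in a nonzero column of $\gamma_1^{-1}-\gamma_2^{-1}$ gives $e\in\Z^2$ with $0<|e|\ll\ell^{15}$ and $|f_\tau(e)|\ll\ell^{-85}$. Every irrational direction of $\tau$ then lies in $\cB(\ell^{20},1)$. By Theorem \ref{roth} again, such cones $\tau$ contain only $o(L^2)$ of the $v$.

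The remaining vectors use $O(Z)$ matrices, one for each pair $\tau,\tau'$. So some $\gamma$ is used by $\gg L^2/Z$ vectors, and it has height $O(Z)$. Let $\cE$ consist of the irrational directions in the corresponding intervals $\sigma\cap\gamma^{-1}\sigma'$.
\end{proof}

\subsection{Matching the corners}

\begin{proof}[Proof of Theorem \ref{rep}]
If the theorem fails, then Lemma \ref{sym} gives $\gamma$ and $\cE$ for arbitrarily large $L$. We will find a cone whose edges and labels are matched by $\gamma$.

{\bf Part I.} Call $\theta$ {\em tame} if $|\theta-\theta_v|\gqs\ell^{-1/100}|v|^{-2}$ for all primitive $v$ with $|v|\lqs\ell$. The other directions have measure $O(\ell^{-1/100}\log\ell)$, and $\gamma$ distorts measure by at most $Z^{O(1)}$. So we may assume that $\theta$ and $\gamma\theta$ are tame for all $\theta\in\cE$. If a cone $[v,v']$ with $|v|\lqs\ell$ contains a tame direction, then $|v'|\lqs\ell^{1/100}|v|$. When the mediant $w_0$ of such a cone has $\ell^{1/5}\lqs|w_0|\lqs\ell$, Lemma \ref{flat}(i) therefore gives
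\begin{equation}\label{dom}
\sum_{v\neq w_0}|\delta_v||v|^2\lqs\ell^{-10}|\delta_{w_0}|,
\end{equation}
the sum being over the interior of the cone.

Some cone of order $\ell^{1/4}$ meets $\cE$ in measure $\gg\ell^{-1/2}/Z$. A cone of order $\ell^{1/3}$ that meets $\cE$ has length $O(\ell^{-2/3+1/100})$, which is smaller. So there are $\theta,\theta'\in\cE$ such that the shortest primitive vector $u$ between them has $\ell^{1/4}<|u|\lqs\ell^{1/3}$. Let $\tilde u$ be the shortest between $\gamma\theta$ and $\gamma\theta'$. Let $\Sigma$ and $\tilde\Sigma$ be the sums of $\delta_vv$ over the primitive vectors in these two intervals. By \eqref{jump} and \eqref{match},
\begin{equation}\label{sums}
\gamma\Sigma=|\det\gamma|\,\tilde\Sigma+O(L^{-1/2}).
\end{equation}
The terms of each sum have the same sign, so $e^{-O(|u|)}\ll|\Sigma|\ll e^{-c|u|}$, and likewise for $\tilde\Sigma$. Hence $|\tilde u|\asymp|u|$.

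Let $w$ be the mediant of the smallest cone that has $u$ as an edge and contains $\theta$. Then $w$ lies between $\theta$ and $u$, the pair $[u,w]$ is a cone, and $|u|<|w|\lqs\ell^{1/2}$ by tameness. Define $\tilde w$ in the same way from $\tilde u$ and $\gamma\theta$. By \eqref{defect} and \eqref{dom},
\begin{equation}\label{two}
N(u)-f_\theta(u)=\delta_w\bigl(1+O(\ell^{-10})\bigr),\qquad N(w)-f_\theta(w)=O(m_w^{-2}),
\end{equation}
and the same holds for $\tilde u,\tilde w,\gamma\theta$. All four labels are $e^{O(\sqrt\ell)}$, so errors of size $L^{-1/2}$ are negligible below.

{\bf Part II.} The cone with mediant $u$ contains $\theta$ and $\theta'$, so \eqref{dom} applies to $\Sigma$. It applies to $\tilde\Sigma$ for the same reason. Then \eqref{sums} shows that $\log(\delta_u/\delta_{\tilde u})=O(\log Z)$ and
\begin{equation}\label{lead}
\gamma u=|\det\gamma|\,\frac{\delta_{\tilde u}}{\delta_u}\,\tilde u+O(\ell^{-9}).
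\end{equation}
The number $\det(\gamma u,\tilde u)$ has denominator $O(Z)$ and size $O(\ell^{-8})$, so it is zero. Thus $\gamma u=t\tilde u$, where $t$ is rational with denominator $O(Z)$. By \eqref{match} and \eqref{two},
\[
N(u)=tN(\tilde u)+O(\ell\,m_u^{-2}).
\]
Also $N(u)-N(\tilde u)=O(\log Z)$, so $|t-1|\ll\ell^{-1/5}$. This forces $t=1$. Then $|m_u-m_{\tilde u}|\ll\ell/m_u$, and as the labels are integers,
\[
\gamma u=\tilde u,\qquad m_u=m_{\tilde u}.
\]
Returning to \eqref{lead}, the rational number $|\det\gamma|$, whose denominator is $O(Z^2)$, must equal $1$.

{\bf Part III.} The first equation of \eqref{two} and its counterpart now give $\delta_w\sim\delta_{\tilde w}$, so $N(w)-N(\tilde w)=o(1)$. The vectors $\gamma w$ and $\tilde w$ lie on the same side of $\tilde u$, and each has determinant $\pm1$ with it. So $\gamma w=\tilde w+t'\tilde u$, with $t'$ rational of denominator $O(Z)$. Applying $f_{\gamma\theta}$,
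\[
N(w)=N(\tilde w)+t'f_{\gamma\theta}(\tilde u)+O(m_w^{-2}).
\]
Since $f_{\gamma\theta}(\tilde u)\gg\ell^{1/4}$, we get $t'=0$. As before, $\gamma w=\tilde w$ and $m_w=m_{\tilde w}$. Lemma \ref{edge} shows that $\tilde u=u$ and $\tilde w=w$. Hence $\gamma=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
We may assume $\ee<1$. The upper bound follows from \eqref{low} with $X=\mu_n$ and $h=(\log X)^{-1+\ee/2}$. There are $(C_T+o(1))L^2$ labels with $N(v)\lqs L$, and all but $o(L^2)$ of them have $\log\mu_n\gqs L/\ell$. If one of these violates the lower bound, then its vector has a partner in the sense of Theorem \ref{rep}, with $\ee/2$ in place of $\ee$. So the violations have density zero.
\end{proof}

\end{document}
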